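# Tracer diffusion and persistence in the three-dimensional Kob–Andersen and Fredrickson–Andersen models

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a tracer in two cooperative kinetically constrained models on $\mathbb Z^3$: the original Kob–Andersen lattice gas and the three-spin facilitated Fredrickson–Andersen model. As the density $q$ of vacancies goes to $0$, the inverse $1/D$ of the diffusion coefficient and the persistence time $\tau$ are doubly exponential in $1/q$. Earlier estimates concern only their double logarithms. We determine their logarithms to leading order: $D=\rho^{1+o(1)}$ and $\tau=\rho^{-1+o(1)}$, where $\rho$ is the probability that the vacancies of a box can rearrange a large region by themselves. In particular $D=\tau^{-1+o(1)}$, so neither model obeys a fractional Stokes–Einstein relation. For the Kob–Andersen model this proves a prediction of Toninelli, Biroli and Fisher.

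## 1. Introduction

Kinetically constrained models describe a glass-forming liquid by a product equilibrium measure and a dynamics in which a local move needs enough vacancies nearby. Two classical examples on $\mathbb Z^3$ are the spin model of Fredrickson and Andersen (1984), which we take in its three-spin facilitated version (FA), and the lattice gas of Kob and Andersen (1993) (KA). In both, a site can be emptied only if three of its six neighbors are empty. Both are cooperative, in the sense that no finite group of vacancies can travel alone.

We compare the diffusion coefficient $D$ of a tracer with the time $\tau$ after which a typical site has relaxed. In an ordinary liquid, the Stokes–Einstein relation says that $D$ is essentially proportional to $1/\tau$. Data on supercooled liquids are better fitted by the fractional relation
$$D\approx\tau^{-\xi},\qquad \xi<1. \tag{1}$$
Jung, Garrahan and Chandler (2004) proposed that kinetic constraints explain (1). Such fits have also been reported for constrained lattice gases; see Garrahan, Sollich and Toninelli (2011). Blondel (2015) computed the order of $D$ in a family of noncooperative models and showed that (1) fails asymptotically in the one-dimensional East model. Blondel and Toninelli (2014) then asked whether other cooperative models could reproduce (1).

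For the KA model, Toninelli, Biroli and Fisher (2004) argued that transport is due to rare mobile cores, and that $D$ vanishes roughly as their density $\Xi^{-3}$, where $\Xi$ is their spacing. Blondel and Toninelli (2018) proved that $D>0$, and Ertul and Shapira (2021) that $\log\log(1/D)$ is of order $1/q$. For the FA model, $\log\log\tau$ is controlled through the bootstrap percolation threshold of Balogh, Bollobás and Morris (2009); see Cancrini et al. (2008) and Hartarsky and Toninelli (2025). Results of this kind, even with a sharp constant, carry no information on $\xi$: replacing $\tau$ by $\tau^\xi$ only adds a constant to $\log\log\tau$.

We prove that in both models $\log(1/D)$ and $\log\tau$ are asymptotic to the logarithm of the inverse density of mobile regions (Theorem 3.1). Thus $\xi=1$. The proof does not compute this density. It shows that every way of producing a large mobile region is, up to negligible factors, no more likely than a particular nested structure, which we call a droplet. It then shows that a droplet can move in all directions at negligible cost.

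Several ingredients come from earlier work. The decomposition of a cluster into growth steps adapts Aizenman and Lebowitz (1988) and Holroyd (2003). Slicing a box between two empty walls goes back to Cerf and Cirillo (1999). Nested mobile droplets were used by Hartarsky, Martinelli and Toninelli (2023) to find the leading order of $\log\tau$ in the two-spin facilitated model. Our test function for $D$ follows Blondel (2015) and Ertul and Shapira (2021), and a comparison with percolation appears in Blondel and Toninelli (2018). The main new steps are Proposition 5.3, which shows that growth proceeds layer by layer at the exact nucleation rate of the model, and Lemma 7.2, which moves a droplet deterministically, also when particles are conserved.

Sections 2 and 3 contain the definitions and the results. Section 4 collects deterministic facts. Sections 5 and 6 bound the probability of a mobile region. Droplets are built and moved in Section 7, and Section 8 completes the proof.

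## 2. Models and notation

Let $\Omega=\{0,1\}^{\mathbb Z^3}$. A site $x$ is *empty*, or a *vacancy*, if $\eta_x=0$. Let $\mu$ be the product measure with vacancy density $q$. It is reversible for both of the following dynamics.

* **FA.** A site with at least three empty neighbors is resampled according to $\mu$ at rate one. The tracer starts at the origin, jumps at rate one between neighboring sites that are both empty, and does not affect the environment.
* **KA.** Two neighbors $x,y$ exchange their contents at rate one, provided each has at least two empty neighbors outside $\{x,y\}$. The tracer is the particle at the origin, under $\mu(\cdot\mid\eta_0=1)$.

The diffusively rescaled tracer converges to $\sqrt{2D}$ times a standard Brownian motion. For a local function $f$, set $G(\eta,x)=x_1+f(\eta_{x+\cdot})$. Then
$$D=\inf_f\mathcal E(f),\qquad \mathcal E(f)=\frac12\,\mu\Big(\sum_{(\eta',x')}c\big((\eta,0),(\eta',x')\big)\,[G(\eta',x')-G(\eta,0)]^2\Big), \tag{2}$$
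where $c$ denotes the rates of the joint process of environment and tracer, and $\mu$ is conditioned on $\eta_0=1$ for KA. See Blondel (2015) for FA, and Spohn (1990) and Blondel and Toninelli (2018) for KA.

The *persistence time* $\tau_0$ is the first time at which the origin is empty in the stationary environment. We call $\tau$ its median, and $\mathcal D$ the Dirichlet form of the environment.

The *box* of a finite set is the smallest box containing it, and its *diameter* is the longest side of that box. A *layer* is a section of thickness one perpendicular to a given unit vector $e\in\{\pm e_1,\pm e_2,\pm e_3\}$. *Height* is measured along $e$, and *width* is the larger of the other two sides. A *segment* is a set of consecutive sites on an axis-parallel line. A *3-path* is a sequence of sites with steps of $\ell^1$-length at most $3$. It defines the notions of 3-connected set and 3-component.

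**Definition 2.1.** Let $V$ be a box. A *wall* $W$ is the empty set, the half-space beyond one face of $V$, or the two half-spaces beyond opposite faces. In the last case $V$ must have at least two layers. Sites of $W$ count as empty, and all other sites outside $V$ as occupied. The *dynamics in $V$ with wall $W$* has the following moves:

* for FA, flips of sites of $V$ with three empty neighbors;
* for KA, legal exchanges inside $V$, and flips of sites of $V$ that are adjacent to $W$ and have three empty neighbors.

The *range* $\langle A\rangle_{V,W}$ of a set of vacancies $A\subset V$ is the set of sites of $V$ that are empty in some configuration reachable from $A$.

For FA the range is the three-neighbor bootstrap closure. For KA it can be smaller. Let $\ell=\lceil\exp(q^{-2})\rceil$ and $\Lambda=[-4\ell,4\ell]^3$. Let $\mathcal M$ be the event that the range of the vacancies of $\Lambda$, with no wall, has a 3-component of diameter at least $\ell$. We set
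$$\rho=\mu(\mathcal M).$$
This quantity depends on the model. Up to powers of $\ell$, which will be negligible, it is the density $\Xi^{-3}$ of mobile regions.

We use the following facts on the two-neighbor bootstrap closure of a finite set $Z$ in $\mathbb Z^2$ or $\mathbb Z^3$ (Aizenman and Lebowitz, 1988).

**(AL)** The closure is a union of boxes at mutual distance at least $3$, each of which meets $Z$. If one of them has diameter larger than $j$, it contains a box of diameter between $j$ and $2j+1$ in which any two consecutive layers meet $Z$.

Throughout, $q$ is small and $c,C$ are positive constants that may change from line to line. An event is *increasing* if it is preserved by adding vacancies.

## 3. Main results

**Theorem 3.1.** *In both the FA and the KA model on $\mathbb Z^3$, as $q\to0$,*
$$\frac{\log(1/D)}{\log(1/\rho)}\to1,\qquad \frac{\log\tau_0}{\log(1/\rho)}\to1\quad\text{in probability}.$$
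*Moreover $cK\le\log(1/\rho)\le CK$, where $K$ is the nucleation length defined in (3) below, and $e^{c/q}\le K\le e^{C/q}$.*

**Corollary 3.2.** *In both models $D=\tau^{-1+o(1)}$. The relation (1) therefore fails as $q\to0$, for every $\xi<1$.*

**Remark 3.3.** The theorem does not exclude that $D\tau$ diverges more slowly than any power of $\tau$. Structural relaxation is measured here by persistence. The KA model has no spectral gap in infinite volume, and we make no claim on the spectral gap of the FA model. Dimension three is used in Lemma 5.2.

## 4. Ranges and clusters

**Lemma 4.1.**

1. *If $W\subset W'$, $V\subset V'\cup W'$ and $A\subset A'\cup W'$, then $\langle A\rangle_{V,W}\subset\langle A'\rangle_{V',W'}\cup W'$.*
2. *The range can be ordered so that each of its sites outside $A$ has three neighbors that come earlier or lie in $W$. It is contained in the box of $A$, and does not depend on walls that do not touch this box.*
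3. *The trace of the range on a layer adjacent to $W$ is closed under the two-neighbor rule in that layer. It is entirely empty in some reachable configuration.*

*Proof.* (1) Let the second system follow the first, so that every site empty in the first is empty in the second. It ignores flips that fill a site, and moves that empty a site it already has empty. It copies the other moves, except that a jump from $x\in V'$ into $W'$ is replaced by a flip at $x$. All these moves are legal.

(2) Order the sites by the number of moves needed to empty them. In both models a site has three empty neighbors when it is emptied. A site outside the box of $A$ has at most one neighbor in this box and one in $W$, so it is never emptied.

(3) Use the coupling of (1) with the same $V$ and $W$. Whenever a particle of the second system jumps into the given layer, remove it at once. This is legal, since it then has three empty neighbors. The second system thus never loses a vacancy of the layer.

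Let $x$ be in the trace. Follow a path that empties $x$, and then the reversed path. The second system ends with $A\cup\{x\}$ empty. Repeating this for each $x$ empties the whole trace. In that configuration, a site of the layer with two neighbors in the trace can be flipped, so it belongs to the trace. ∎

Fix a wall. *Clusters* are defined recursively. A single vacancy is a cluster, and the union of two disjoint clusters whose ranges are within $\ell^1$-distance $3$ is a cluster. Each cluster thus comes with a binary *merging tree*.

A box with at least six layers is *crossed* in direction $e$ if, with walls on both sides, the range of its vacancies contains a 3-path from its first three layers to its last three layers.

**Lemma 4.2.**

1. *The range of a cluster is 3-connected. Every finite $A$ is a disjoint union of clusters whose ranges are the 3-components of $\langle A\rangle$.*
2. *When two clusters merge, each side of the new box is at most the sum of the two corresponding sides plus $2$. A cluster of diameter larger than $60$ has $21$ vacancies in a cube of side $122$.*
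3. *Six or more consecutive layers of a crossed box form a crossed box. The same holds for the box of a cluster, if the wall is empty or parallel to the layers. A crossed box with $n$ layers contains a cluster, for its two walls, of height at least $n-4$.*

*Proof.* The first statement of (1) follows by induction from Lemma 4.1(1) and (2). For the second, merge clusters as long as possible. The vacancies involved in one move are within distance $3$ of each other, so clusters whose ranges are further apart evolve separately.

The bound on the sides follows from Lemma 4.1(2). By induction, any three consecutive layers of the box of a cluster meet the cluster. Apply this to a minimal cluster of diameter larger than $60$ in the merging tree. This proves (2).

Part (3) follows from (1) and Lemma 4.1(1). ∎

## 5. Growth proceeds layer by layer

**Remark 5.1.** Here is the heuristic picture. An empty face of area $a$ advances by one layer when that layer contains a two-dimensional critical droplet. If these have density $K^{-2}$, the advance has probability about $1-e^{-a/K^2}$. Growing a cube past the size $K$ then has probability $e^{-\Theta(K)}$. To get the leading order of this exponent we need $K$ up to a factor $1+o(1)$, which is far beyond any explicit estimate. We therefore define $K$ through the dynamics itself, and show that other ways of crossing a layer are negligible.

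Set $\theta=\log(1/q)$ and
$$H=\lceil q^{-1}\theta^{-1/2}\rceil,\quad m=\lceil q^{-1}\theta^{-1/4}\rceil,\quad w=\lceil q^{-3}\rceil,\quad r=w^2,\quad s=r^2 .$$
Thus $H\ll m\ll1/q$. We partition every layer along the coordinate grid into $s\times s$ *squares*, and each square into $r\times r$ *tiles*. A tile is *interior* if it does not touch the boundary of its square.

Given a tile, let $V$ be the box whose base is the concentric $3r\times3r$ square and which extends over $H$ layers in direction $e$. Put a wall behind the base. The tile is *$e$-nucleated* if the range of the vacancies of $V$ contains a segment of $w$ sites in the base. This event is increasing. Let $\nu$ be its probability, and define
$$K=r/\sqrt\nu. \tag{3}$$

Next to a wall, an empty square grows as long as each new row and column contains a vacancy. Hence $\nu\ge q\prod_{k\ge1}(1-(1-q)^k)^2\ge e^{-C/q}$.

For an upper bound, put a second wall after the first two layers of $V$. Consider a column of these two layers that contains no vacancy. The first site emptied in it has two empty lateral neighbors. So nucleation implies that the two-neighbor closure of the projected vacancies of the two layers contains a segment of $w$ sites. In that case we call the pair of layers *hot* for the tile. By (AL) with $j=c/q$, a pair is hot with probability at most $e^{-c/q}$. Therefore
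$$e^{c/q}\le K\le e^{C/q}. \tag{4}$$
In particular, the exponential of any polynomial in $1/q$ is $e^{o(K)}$.

A *slice* is a box of height $m$ and width at most $K^2$. A *worm* is the range $S$ of a cluster, for a single wall, with the following properties:

* $S$ lies in the first $H$ layers above the wall and has width at most $r$;
* $S$ has height larger than $H/3$ or width larger than $r/3$;
* the trace $S_1$ of $S$ on the first layer contains no segment of $w$ sites.

A slice is *anomalous* if some of its vacancies generate a worm, for some wall parallel to its layers.

**Lemma 5.2.** *A slice is anomalous with probability at most $\exp(-c\sqrt\theta/q)$.*

*Proof.* There are at most $e^{C/q}$ choices for the wall and the box of the worm, so we may fix them.

Suppose first that the height exceeds $H/3$. The box then contains $\lfloor H/210\rfloor$ disjoint crossed boxes of $70$ layers. By Lemma 4.2, each has $21$ vacancies in a cube of side $122$. These events are independent and have probability at most $Cr^2q^{21}\le q$. The product is at most $\exp(-c\sqrt\theta/q)$.

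Now suppose that $S$ has extent larger than $r/3$ in a lateral direction, say $e_1$. It traverses $\lfloor w/30\rfloor$ disjoint strips of dimensions $10w\times r\times H$. Call a column of a strip *marked* if it contains a vacancy, which has probability at most $qH$. Call the strip *typical* if:

* (T1) no cube of side $\theta$ contains $21$ vacancies of the strip;
* (T2) no sequence of marked columns with steps at most $\theta^{1/10}$ joins two columns at distance $w$ or more.

Union bounds show that a strip is typical with probability tending to $1$. For (T2) we use that $qH\theta^{1/5}\to0$. All the strips are therefore atypical with probability at most $2^{-\lfloor w/30\rfloor}$. It remains to show that $S$ cannot traverse a typical strip.

Let the strip be $\{0<x_1\le10w\}$, and set $I_j=\{jw<x_1\le(10-j)w\}$. Order $S$ as in Lemma 4.1(2), and let $S(t)$ consist of its first $t$ sites. Let $T(t)\subset S_1$ be the two-neighbor closure of the trace of $S(t)$ on the first layer. Let $O(t)$ be the set of sites of $S(t)$ whose column is not in $T(t)$.

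*Step 1. In $I_1$, every column of $O(t)$ is within distance $1$ of a marked column.*

Let $x\notin T(t)$ be such a column. Since $T(t)$ is closed, $x$ has at most one neighbor in $T(t)$. By symmetry assume that $x+e_1$ and $x\pm e_2$ are not in $T(t)$. The two points $x+e_1\pm e_2$ cannot both be in $T(t)$, since then $x+e_1$ would be. So $x$ lies in a $2\times2$ square disjoint from $T(t)$.

The first site of $S(t)$ above this square is not in the first layer, and it has at most two earlier neighbors. It must therefore be a vacancy.

*Step 2. In $I_3$, every site of $O(t)$ is within bounded distance of a vacancy.*

Let $U$ be a connected component of $O(t)$ that meets $I_3$. By Step 1 and (T2), $U\subset I_1$. A site of $U$ that is not a vacancy has three earlier neighbors in $S$, and at most one of them lies above $T(t)$. So $U$ is contained in the two-neighbor closure of its own vacancies. By (AL) and (T1), its diameter is at most $42$.

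*Step 3. In $I_4$, every site of $S_1$ is within bounded distance of a vacancy.*

Let $Z$ be the set of sites of $S_1$ that are not yet in $T(t)$ when they are added to $S(t)$. Then $S_1$ is the two-neighbor closure of $Z$. A site of $Z$ has one neighbor in the wall and at most one earlier lateral neighbor. So either it is a vacancy, or the site above it belongs to $O(t)$. By Step 2, each site of $Z\cap I_3$ is within bounded distance of a vacancy.

The rectangles of $S_1$ have sides less than $w$, so those that meet $I_4$ lie in $I_3$. If one of them had diameter larger than a suitable constant, (AL) would give $21$ vacancies in a cube of bounded side, contrary to (T1). Each rectangle meets $Z$, and the claim follows.

By Step 1 at the final time and Step 3, all columns of $S$ in $I_4$ are within bounded distance of marked columns. A 3-path of $S$ across $I_4$ would then contradict (T2). ∎

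**Proposition 5.3.** *Number the layers of a slice from $1$ to $m$ in direction $e$. Suppose that the slice is crossed and not anomalous. Then there is $\alpha\in\{1,\dots,m\}$ such that every layer $t\le\alpha-H$ has an $e$-nucleated tile meeting the slice, and every layer $t>\alpha+H$ has a $(-e)$-nucleated tile meeting the slice.*

Note that the first family of events depends only on layers $1,\dots,\alpha$, and the second only on layers $\alpha+1,\dots,m$.

*Proof.* Let $t$ be the first layer with no such $e$-nucleated tile, with $t=m+1$ if there is none. Let $t'$ be the last layer with no such $(-e)$-nucleated tile, with $t'=0$ if there is none. If $t'<t+2H$, take $\alpha=\min(t+H-1,m)$.

Otherwise, layers $t,\dots,t'$ form a crossed box, which contains a cluster of height larger than $H$. In its merging tree, take a minimal cluster of height larger than $H/3$ or width larger than $r/3$. It has height at most $2H/3+2$ and width at most $2r/3+2$, so it touches at most one of the two walls.

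If it touches the wall behind $t$, its range has no segment of $w$ sites in layer $t$, because a tile meeting that segment would be $e$-nucleated. The same holds for $t'$. If it touches neither wall, we can place a wall two layers away without changing its range. In each case the range is a worm, a contradiction. ∎

We will need to discard nucleations that occur in a small part of the cross-section. Consider consecutive slices with the same cross-section and $h$ layers in total. Fix a family of tile positions of total area $aK^2$. Call a layer *exempt* if its slice is anomalous, or if one of these tiles is nucleated in it, in either orientation, by an event that depends only on the layers of its slice.

**Lemma 5.4.** *For every $\lambda>0$, the number $Y$ of exempt layers satisfies*
$$\mu(e^{\lambda Y})\le\exp\big(C(\lambda)(a+o(1))h\big).$$

*Proof.* Fix a slice and a tile position, and let $Y'\le m$ count the layers in which this tile is nucleated. We have $\mu(Y'>0)\le2m\nu$. If $Y'>k$, there are at least $k/4$ disjoint hot pairs, so $\mu(Y'>k)\le(me^{-c/q})^{k/4}$. Choose the constant $k$ so that this is at most $\nu e^{-1/q}$. Since $m=o(1/q)$,
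$$\mu(e^{10\lambda Y'})\le1+C(\lambda)m\nu .$$

Split the tile positions into nine classes according to their coordinates modulo $3$. Within a class, the variables $Y'$ of all tiles and all slices are independent. There are at most $aK^2/r^2=a/\nu$ tiles and $h/m$ slices. So the total count of one class has exponential moment of order $10\lambda$ at most $e^{C(\lambda)ah}$.

Anomalies form a tenth class. They are independent from slice to slice, and $e^{10\lambda m}\mu(\text{anomalous})\to0$ by Lemma 5.2. Hölder's inequality concludes. ∎

## 6. Upper bound on the probability of a mobile region

Take $n$ squares and the $s$ layers above them. Let $P_n$ be the probability that each of the first $s-H$ layers has an $e$-nucleated interior tile in one of these squares. It depends only on $n$ and is nondecreasing. For $u>0$ set
$$\varphi(u)=-\frac1s\log P_{\lceil uK^2/s^2\rceil},\qquad g(u)=-\log(1-e^{-u/10}).$$

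A square contains at least $r^2/10$ interior tiles with independent nucleation events. Hence, if $n\ge uK^2/s^2$,
$$\mu(\text{a given layer is nucleated in an interior tile of one of $n$ squares})\ge e^{-g(u)}. \tag{5}$$
By Harris' inequality, $\varphi\le g$.

Fix $\sigma,\varepsilon\in(0,1)$ and a large $\beta$ with $\beta/\sigma\in\mathbb N$. For $x\in\mathbb R_+^3$ write $|x|=x_1+x_2+x_3$ and
$$F_i(x)=\varphi\Big(\prod_{j\ne i}(x_j/K+\sigma)\Big)\le g(\sigma^2).$$
The functions $F_i$ are nonincreasing. Define
$$\Phi(b)=\inf\sum_k\sum_{i=1}^3(x_i^{k+1}-x_i^k)\big(F_i(x^k)-\varepsilon\big)^+,$$
where the infimum is over finite nondecreasing sequences that start at $0$ and end at a point $\ge b$. Then $\Phi$ is nondecreasing. Concatenating sequences gives
$$\Phi(b+b')\le\Phi(b)+\Phi(b'),\qquad \Phi(b)\le\Phi(a)+\sum_i(b_i-a_i)(F_i(a)-\varepsilon)^+\quad(a\le b). \tag{6}$$
Let $\Phi_*=\inf\{\Phi(b):|b|\ge\beta K\}$. Note that $\Phi_*\le g(\sigma^2)\beta K$.

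Let $R'\subset R$ be boxes with side vectors $a$ and $b$. Beyond each of the six faces of $R'$ lies a *side* of $R$, made of full layers of $R$. Cut each side into slices, discarding fewer than $m$ layers. Let $\mathcal C(R',R)$ be the event that all these slices are crossed. It does not depend on the configuration in $R'$.

**Lemma 6.1.** *There is $\delta=\delta(\sigma,\beta,\varepsilon)>0$ such that, uniformly for $|b|\le3\beta K$ and $|b|-|a|\le\delta K$,*
$$\mu(\mathcal C(R',R))\le\exp\Big(-\sum_i(b_i-a_i)(F_i(a)-\varepsilon)^++o(K)\Big).$$

*Proof.* We ignore the directions with $F_i(a)\le\varepsilon$. Let $h$ be the sum of $b_i-a_i$ over the others.

In each side, call a tile *main* if it is interior to a square contained in the cross-section of $R'$. The other tiles that meet the cross-section of $R$ have total area at most $(6\beta\delta+o(1))K^2$. We define exempt layers with respect to these other tiles.

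Fix $\gamma>0$, and take $\lambda=(g(\sigma^2)+1)/\gamma$. Apply Lemma 5.4 and Hölder's inequality over the six sides. If $\delta$ is small enough, there are $\gamma h$ or more exempt layers with probability at most $e^{-g(\sigma^2)h}$. This is within the claimed bound.

Otherwise, we fix the set of exempt layers and, in each slice, the value $\alpha$ of Proposition 5.3. The number of choices is at most $\exp([\gamma\log(e/\gamma)+o(1)]h)$. Each nonexempt layer at distance more than $H$ from $\alpha$ is then nucleated in a main tile, with a prescribed orientation.

Nucleation events in main tiles of different sides depend on disjoint sets of sites. So do those of different slices, and those of the two parts of a slice. We may therefore reflect the second part of each slice without changing the probability. For a side of thickness $h'$ in direction $i$, we obtain the probability that a prescribed set $J$ of layers are all $e$-nucleated in main tiles.

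Increase the number of squares to the number $n$ used in the definition of $F_i(a)$. By Harris' inequality and (5), requiring nucleation in the layers outside $J$ as well reduces the probability by a factor at most $e^{g(\sigma^2)(h'-|J|)}$. By independence, all $h'$ layers are nucleated with probability at most $P_n^{\lfloor h'/s\rfloor}$. The side thus contributes at most
$$\exp\big(-h'F_i(a)+g(\sigma^2)(s+h'-|J|)\big).$$
The sum of $h'-|J|$ over the sides is at most $\gamma h+o(h)+6m$. It suffices to choose $\gamma$ with $\gamma\log(e/\gamma)+\gamma g(\sigma^2)<\varepsilon$. ∎

**Proposition 6.2.** *We have $\rho\le\exp(-\Phi_*+o(K))$ and $\rho\le e^{-cK}$.*

*Proof.* Let $p(b)$ be the probability that a given box $R$ with side vector $b$ is the box of a cluster of vacancies, with no wall. This event is increasing. Let $T=\delta K/2$. We prove by induction on $k$ that
$$p(b)\le\exp(-\Phi(b)+o(K))\qquad\text{uniformly for }|b|\le\min(kT,3\beta K). \tag{7}$$
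Only a bounded number of steps is needed.

For $k=2$, the event $\mathcal C(R',R)$ holds with $R'$ any single site of $R$, by Lemma 4.2(3). So (7) follows from Lemma 6.1 and (6).

For larger $|b|$, descend the merging tree as long as some child has a box with sum of sides larger than $|b|-T$. We stop at a cluster with box $R'$ and side vector $a$, where $|a|>|b|-T$. Its two children have side vectors $b',b''$ with $|b'|,|b''|\le|b|-T$ and $a\le b'+b''+(2,2,2)$.

The two children are disjoint, and $\mathcal C(R',R)$ holds and is independent of the configuration in $R'$. By the inequality of van den Berg and Kesten (1985), a given choice of the three boxes has probability at most $p(b')p(b'')\mu(\mathcal C(R',R))$. There are $K^{O(1)}$ choices. The induction hypothesis, Lemma 6.1 and (6) give (7).

On $\mathcal M$ there is a cluster in $\Lambda$ with $\beta K\le|b|\le2\beta K+6$. There are $e^{o(K)}$ possible boxes, which proves the first bound.

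For the second, fix a small $\delta'>0$. On $\mathcal M$ there is a cluster of diameter between $\delta'K$ and $2\delta'K+2$. Slice its box along the longest side, and define exempt layers using all the tiles that meet the cross-section. By Proposition 5.3, at least half of the $h\ge\delta'K/2$ layers are exempt. Lemma 5.4 with $\lambda=4$ and $a=5\delta'^2$ bounds the probability by $e^{-h}$ if $\delta'$ is small. ∎

## 7. Mobile droplets

### 7.1. Definition and probability

Partition $\mathbb Z^3$ along the coordinate grid into *cells*, which are cubes of side $s$. A cell is *good* if each of its segments of $w$ sites contains a vacancy.

Number the layers of a cell $c$ in direction $e$, and write $c+e$ for the next cell. Consider the dynamics in the box formed by layers $t,\dots,s$ of $c$ and by $c+e$, with a wall behind layer $t$. The cell $c$ is an *$(e,t)$-key* if the range contains all of layer $t$ of $c$. It is an *inner* key if this remains true when $c+e$ is removed from the box. We record three facts.

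* An empty cell is an inner key for all $e$ and $t$.
* A cell is an inner $(e,t)$-key with probability at least $e^{-C/q}$, by the growth of a square used for (4).
* A good cell with an $e$-nucleated interior tile in layer $t$ is an $(e,t)$-key, and an inner one if $t\le s-H$. Indeed, by Lemma 4.1(3) the segment spreads to the whole layer.

From now on boxes are made of cells. A *sheet* is a box of thickness one cell. A sheet perpendicular to $e$ is *$e$-open* if it contains an $(e,t)$-key for every $t$.

A *slab* attached to a box $R$ in direction $e$ is a box with the same cross-section that extends $R$ in that direction. It is *passable with margin $j$* if each of its sheets is $e$-open, and becomes $(-e)$-open when every cell of the slab is reflected in place in direction $e$. Here we only allow keys at distance at least $j$ cells from the lateral faces. A key whose second cell is outside the slab must be inner. Note that reflection turns an inner $(e,t)$-key into an inner $(-e,t)$-key.

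Let $\kappa=\lceil q^{-2}\rceil$. A *droplet of depth $k$ and margin $j$* consists of boxes $R_0\subset\dots\subset R_k$ and a configuration of good cells in $R_k$ such that:

* $R_0$ is an empty cube of $\kappa^3$ cells, called the *core*;
* each $R_{i+1}\setminus R_i$ is a slab attached to $R_i$ in a positive coordinate direction, and is passable with margin $j$.

This property is increasing.

A *block* is a cube of $L^3$ cells of the coordinate grid, where $L=\lceil e^{C_1/q}\rceil$. A block is *good* if all its cells are good and each of its sheets contains an inner $(e,t)$-key for all $t$ and both normal directions $e$. If $C_1$ is large, a block is good with probability tending to $1$. Goodness is preserved when all cells are reflected in place in one direction.

For KA, the core will store particles. Choose an ordered list of at least $(\kappa s/5)^3$ *slots* in the core, at distance at least $4$ from each other and from its complement.

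We will fix boxes $R_0\subset\dots\subset R_N$, where $R_N$ is a block. A block *carries a droplet* if it is good, its slabs are passable with margin $N+1$, and its core is in the following state. For FA the core is empty. For KA exactly the first half of the slots are occupied and the rest of the core is empty. Let $\pi$ be the probability of this event.

**Proposition 7.1.** *For every $\varepsilon'>0$, one can choose $\sigma,\beta,\varepsilon$ and the boxes $R_i$, with $N=O(1/q)$, so that $\pi\ge\exp(-\Phi_*-\varepsilon'K)$ for small $q$.*

*Proof.* The state of the core has probability $e^{-o(K)}$. Given this state, the block is good with probability at least $1/2$. By Harris' inequality it suffices to add up the costs, that is, minus the logarithms of the probabilities, of increasing events that make the slabs passable when the cells are good.

Suppose that a slab has at least $uK^2/s^2$ cells per sheet within the margin. We use two estimates, with thickness measured in sites.

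(a) *The cost is at most $2g(u)$ per layer, plus $2s^3\theta$.* Require an empty central cell in the first and last sheets. In every other layer require one nucleated interior tile for each of the two conditions in the definition, and use (5).

(b) *The cost is at most $\varphi(u)+o(1)$ per layer.* In each sheet require the event defining $P_n$. For each of the last $H$ layers of the sheet, require that the central cell be an inner key. This adds $CH/(qs)=o(1)$ per layer. All these keys are inner, so the condition after reflection holds automatically.

We build the boxes in three stages, rounding sides up to multiples of $s$.

First, go from the core to a cube of side $3\sigma K$ by doubling the side, with three slabs per doubling. By (a), this costs at most $C\sigma\log(1/\sigma)K+o(K)$.

Second, take a sequence whose cost in the definition of $\Phi_*$ is at most $\Phi_*+1$. Interpolate it linearly, and let $x^j$ be the point with $|x^j|=j\sigma K$, for $0\le j\le\beta/\sigma$. Since the $F_i$ are nonincreasing,
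$$\sum_j\sum_i(x_i^{j+1}-x_i^j)F_i(x^{j+1})\le\Phi_*+1+\varepsilon\beta K .$$
Pass through the boxes with sides $x_i^j+3\sigma K$, using three slabs per step. During step $j$, the sides of the cross-sections exceed the corresponding $x_i^{j+1}+\sigma K$, even after the margins are removed. By (b), this stage costs at most $\Phi_*+\varepsilon\beta K+o(K)$.

Third, the last box has all sides at least $3\sigma K$ and one side at least $\beta K/3$. Extend it to a cube of side $2\beta K$, treating the longest direction last. Then double the side until the block is reached. By (a), this costs at most
$$C\beta K\Big(g(\sigma\beta/2)+\sum_{k\ge0}2^kg(4^k\beta^2)\Big)+o(K).$$

We have used $O(\log L)$ slabs. Choose $\sigma$ small, then $\beta$ large, then $\varepsilon$ small. ∎

### 7.2. Moving a droplet

We first work with an auxiliary dynamics in which the core absorbs and emits particles. A *state* is a configuration together with an empty cube $Q$ of $\kappa^3$ cells, the current core. A *tower* is an empty set formed by the first $t$ layers of a cell that shares a face with $Q$, counted from that face. The *auxiliary moves* are:

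* translating $Q$ by one cell, if the new cube is empty;
* a legal move of the model outside $Q$;
* for KA, flipping a site that has three empty neighbors and is adjacent to the union of $Q$ and a tower, but lies outside this union. The tower may have height zero.

Each move can be reversed. A path is *inside* a region if it only changes sites of the region, keeps the core there, and is legal whatever the configuration outside.

For a box $R$ and a direction $e$, the *front* is the sheet $(R+e)\setminus R$ and the *back* is $R\setminus(R+e)$. The *shift* of $R$ translates the contents of $R$ by one cell in direction $e$. It also carries the contents of the front to the back, reflecting each of these cells in direction $e$.

We write the shift as a product of transpositions. List the cells $y$ of $R$ lexicographically, first by decreasing $y\cdot e$ and then by the other two coordinates. For each $y$ in turn, exchange the contents of $y$ and $y+e$, reflecting a front cell the first time it moves. An initial part of this product is a *partial shift*.

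All of this takes place in two adjacent blocks. An *operation* is one of the following, or its inverse:

* rewriting one cell;
* a partial shift of a box;
* a succession of shifts of $R,R+e,\dots,R+te$.

The number of operations is the exponential of a polynomial in $1/q$. A path has *complexity* $\Delta$ if each of its configurations is obtained from the first by at most $\Delta$ operations.

**Lemma 7.2.** *Let $k\le N$, and let $\omega$ be a droplet of depth $k$ and margin $k$ in $R=R_k$. Each of the following can be done by auxiliary moves with complexity at most $C(k+1)\kappa^2$.*

* **(A)** *Bring the core to any prescribed cube of $\kappa^3$ cells of $R$, by a path inside $R$.*
* **(B)** *Empty any prescribed cell of $R$ and restore the rest of the state, by a path inside $R$.*
* **(C)** *If the front consists of good cells and is $e$-open, empty any prescribed cell of the front and restore the rest of the state.*
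* **(D)** *If moreover the margin is $k+1$ and the back is $(-e)$-open after the shift, perform the shift and bring the core to $R_0+e$.*

*In (C) and (D), the path is inside the union of $R$, its front, and the second cells of the non-inner keys that are used.*

*Proof.* For $k=0$, (A) and (B) are trivial. We show that (A) and (B) at depth $k$ imply (C) and (D) at depth $k$, and then (A) and (B) at depth $k+1$.

*Proof of (C).* Let $c,c'$ be neighboring cells of the front. By (A), we can bring the core against both, act on them, and then reverse the path given by (A). Write $[c,t]$ for the state obtained from $\omega$ by emptying the first $t$ layers of $c$.

A tower of height $t$ in $c$ can be *copied* to $c'$. We treat the layers of $c'$ in order, and each layer line by line, moving away from $c$. Each new line has an empty line beside it and an empty layer beneath it. It contains a vacancy, because $c'$ is good. So it can be emptied one site at a time. Copying from $c$ to $c'$, and then reversing the copy from $c'$ to $c$, joins $[c,t]$ to $[c',t]$.

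Now let $c$ be an $(e,t)$-key, and start from $[c,t-1]$. The tower, or the core if $t=1$, plays the role of the wall. By Lemma 4.1(3), some path in $c\cup(c+e)$ empties layer $t$ of $c$. Copy the resulting tower of height $t$ to $c'$, and reverse that path. Then erase the tower of height $t-1$ in $c$ by reversing a copy. We have reached $[c',t]$.

Starting from $\omega=[c,0]$ and visiting a key for each $t$, we reach $[c,s]$ for any prescribed $c$. At most three cells outside $R$ differ from $\omega$ at any time.

*Proof of (D).* Let $\omega_n$ be the configuration after $n$ transpositions, and let the next transposition be that of $y$ and $y+e$. Draw the three axes through a central cell of $R_0$. Let $Z_n$ consist of:

* the cells of $R_0\cup(R_0+e)$;
* the cells $y$ and $y+e$;
* the cells of $R\cup(R+e)$ on these axes whose position along the axis is within $3$ of that of $y$, or of a face of some $R_i$.

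Let $\xi_n$ be $\omega_n$ with $Z_n$ emptied. It is also $\omega_{n+1}$ with $Z_n$ emptied. We claim that $\xi_n$ is a droplet of margin $k$, both for the boxes $R_i$ and for the boxes $R_i+e$.

Both cores are empty and all cells are good. A sheet whose position is within $3$ of $y$ or of a face contains an empty cell on an axis. This cell is at distance at least $\kappa/2-2\ge k$ from the lateral faces, so the sheet satisfies both conditions. For any other sheet there are two cases.

* The slab is attached in a direction parallel to $e$. Then the sheet and its two neighbors are three consecutive sheets of the original slab, either all in place or all translated by $e$.
* The slab is attached in a direction $e'$ perpendicular to $e$. A key $c$ of the sheet and its second cell $c\pm e'$ lie on the same side of $y$ in the lexicographic order. So both are in place or both are translated by $e$. The key survives, and loses at most one unit of margin.

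This proves the claim. The front of $\xi_n$ also contains an empty cell.

By (B) and (C), we can now go from $\omega$ to $\xi_0$. We can also go from each of $\xi_n$ and $\xi_{n+1}$ to the configuration $\omega_{n+1}$ with $Z_n\cup Z_{n+1}$ emptied. In this way we reach the last $\xi_n$, which is the shifted configuration with $Z_n$ emptied.

Move the core to $R_0+e$. The shifted configuration is a droplet for the boxes $R_i+e$, and its back is $(-e)$-open. So (B), and (C) in direction $-e$, join it to the present state.

The original core stays inside $R_0\cup(R_0+e)$, so at most $\kappa^2+C(k+1)$ cells of $Z_n$ are nonempty in $\omega_n$. Since $k\le\kappa$, the complexity of (D) exceeds that of (A) and (B) by at most $C\kappa^2$.

*From depth $k$ to depth $k+1$.* Let $\omega$ have depth and margin $k+1$. Because the last slab is passable, (D) lets us shift $R_k$ through it one sheet at a time.

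For (A), stop when the translate of $R_k$ contains the prescribed cube, and use (A) at depth $k$.

For (B), a cell of $R_k$ is handled by (B) at depth $k$. For a cell $c$ of the slab, stop when $c$ lies in the front and empty it by (C). Then reverse the succession of shifts that belongs to the droplet $\omega$ with $c$ emptied.

A succession of shifts counts as one operation, so the complexity grows by at most $C\kappa^2$ from one depth to the next. ∎

Let $B$ and $B'$ be adjacent blocks, with $B'$ in direction $e$ from $B$. Let $\Theta_{B,B'}$ exchange their contents, reflecting in direction $e$ each cell that goes from $B'$ to $B$. This map preserves $\mu$. Let $\mathcal A_{B,B'}$ be the event that $B$ carries a droplet and $B'$ is good. Let $z_B$ be the first slot of the core of $B$ for KA, and a fixed site of that core for FA.

**Proposition 7.3.** *For every function $h$ on $\Omega$,*
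$$\mu\big(\mathbf 1_{\mathcal A_{B,B'}}(h\circ\Theta_{B,B'}-h)^2\big)\le e^{o(K)}\mathcal D_{B\cup B'}(h), \tag{8}$$
*where $\mathcal D_{B\cup B'}$ keeps only the transitions in $B\cup B'$. For $f$ and $G$ as in (2),*
$$\mu\big(\mathbf 1_{\mathcal A_{B,B'}}[G(\Theta_{B,B'}\eta,z_{B'})-G(\eta,z_B)]^2\big)\le e^{o(K)}\mathcal E(f). \tag{9}$$

*Proof.* Regard the core as empty. Applying Lemma 7.2(D) $L$ times gives an auxiliary path that performs $\Theta_{B,B'}$, with complexity $\Delta\le CN\kappa^2$. We turn it into a path of the true dynamics.

For FA, the auxiliary moves are true moves. The tracer walks inside the core when the core is translated.

For KA, along the auxiliary path the number of particles changes by at most $\Delta s^3=o((\kappa s)^3)$. We restore conservation by filling the appropriate number of slots, in their order, with the tracer in the first one. These particles do not affect the moves outside the core. A translation of the core is performed by moving each of them one site at a time, which is legal because they are isolated.

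It remains to realize the flips. The union of the core and a tower, with some occupied slots removed, is connected, and each of its sites has three neighbors in it. A single particle can therefore travel freely in this set. So a flip is realized by moving a particle between the flipped site and the first free or last occupied slot. At the end, the number of stored particles has returned to its initial value.

In both models, every configuration of the true path is obtained from $\eta$ by a number of operations that is polynomial in $1/q$, and the tracer stays in $B\cup B'$. After erasing loops, we have three bounds:

* the path has length $e^{o(K)}$;
* a given state lies on the paths of at most $e^{o(K)}$ initial configurations;
* the $\mu$-weights of the configurations along a path differ by factors $e^{o(K)}$.

All nonzero rates are at least $q$. The Cauchy–Schwarz inequality along the path gives (8). It also gives (9), after summing over the position of the tracer and using translation invariance. ∎

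## 8. In both models, $D\approx1/\tau$

### 8.1. Upper bound on $D$ and lower bound on $\tau_0$

Consider the range, with no wall, of the vacancies in $x+[-2\ell,2\ell]^3$. Let $\Gamma(\eta,x)$ be the 3-component of $x$ in this range, with $\Gamma(\eta,x)=\emptyset$ if $x$ is not in it.

Suppose that $\eta\notin\mathcal M$ and $\|x\|_1\le1$. By Lemma 4.2(1), $\Gamma(\eta,x)$ is also the 3-component of $x$ in the range of the vacancies of $\Lambda$. A transition that changes a site of $[-3\ell,3\ell]^3$ is a move of the dynamics in $\Lambda$, so it preserves that range. Consequently, $\Gamma(\cdot,0)$ can change only in a transition that starts in $\mathcal M$ and modifies $[-2\ell,2\ell]^3$. Moreover, outside $\mathcal M$, a jump of the tracer keeps it in the same 3-component.

Let $G(\eta,x)$ be the largest first coordinate in $\Gamma(\eta,x)\cup\{x\}$. It has the form required in (2), with $0\le f\le2\ell$. Hence
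$$D\le C\ell^5\rho=\rho\,e^{o(K)}. \tag{10}$$

Next we check that $\mu(\Gamma(\eta,0)\ne\emptyset)\to0$. If $\Lambda$ contains a cluster of diameter larger than $q^{-3}$, it contains one of diameter at most $2q^{-3}+2$ with that property. The box of this cluster contains $q^{-2}$ disjoint crossed slices. By Lemma 5.2, Proposition 5.3 and (4), each is crossed with probability at most $e^{-c/q}$. A union bound over the boxes shows that such clusters are absent with probability tending to $1$.

Within distance $q^{-3}$ of the origin, with probability tending to $1$, no cube of side $122$ has $21$ vacancies. So a cluster whose range contains the origin has diameter at most $60$. But with probability tending to $1$ there is no vacancy within distance $60$ of the origin.

The origin can be empty only when $\Gamma(\eta,0)\neq\emptyset$. By stationarity,
$$\mathbb P(\tau_0\le t)\le o(1)+C\ell^3\rho\,t. \tag{11}$$

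### 8.2. Lower bound on $D$

Let $\chi$ record which blocks are good. Given $\chi$, the good blocks carry droplets independently, each with probability $\pi'\in[\pi,2\pi]$. If $B$ and $B'$ are good, $\Theta_{B,B'}$ preserves $\chi$. It maps the law conditioned on $\chi$ and a droplet in $B$ to the law conditioned on $\chi$ and a droplet in $B'$.

Take an $n\times n$ square of blocks in a plane containing $e_1$. By a Peierls bound, with probability tending to $1$ as $n\to\infty$, every top-to-bottom path of blocks, diagonal steps allowed, contains at least $n/2$ good blocks. By Menger's theorem there are then at least $n/2$ disjoint left-to-right paths of good blocks. Choose such a family as a function of $\chi$.

Fix a local function $f$. If the first block of one of these paths carries a droplet, move it to the last block by the maps $\Theta$. In doing so, $G$ increases by at least $(n-1)Ls-2\|f\|_\infty$. Sum over the paths and integrate. Each pair of blocks is used at most once for a given $\chi$, so for large $n$,
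$$\frac n4\,\pi'\big((n-1)Ls-2\|f\|_\infty\big)\le\sum_{B,B'}\mu\big(\mathbf 1_{\mathcal A_{B,B'}}\,|G(\Theta_{B,B'}\eta,z_{B'})-G(\eta,z_B)|\big).$$
By the Cauchy–Schwarz inequality and (9), the right side is at most $4n^2(\pi e^{o(K)}\mathcal E(f))^{1/2}$. Letting $n\to\infty$ and using (2), we get
$$D\ge\pi\,e^{-o(K)}. \tag{12}$$

### 8.3. Upper bound on $\tau_0$

Place the blocks so that the origin is the lowest corner of a block $B_0$. When $B_0$ carries a droplet, the origin is a corner of its core, and is therefore empty.

Fix $\zeta>0$. The infinite cluster of supercritical bond percolation on $\mathbb Z^3$ is almost surely transient (Grimmett, Kesten and Zhang, 1993). The edges joining good blocks dominate a bond percolation whose parameter tends to $1$ (Liggett, Schonmann and Stacey, 1997). So there is a constant $C_\zeta$ such that, for small $q$, the following event $\mathcal T$ has probability at least $1-\zeta$: the effective resistance from $B_0$ to infinity through good blocks is at most $C_\zeta$.

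On $\mathcal T$, the unit current flow is the mean of a random self-avoiding path $\gamma$ of good blocks starting at $B_0$ (Lyons and Peres, 2016). The probabilities $\psi_\chi(B,B')$ that $\gamma$ uses an edge satisfy $\sum\psi_\chi^2\le C_\zeta$.

Let $n=\lceil4/(\zeta\pi')\rceil$. Let $M(\eta)$ be the average over $\gamma$ of the fraction of its first $n$ blocks that carry a droplet. Given $\chi$, this variable has mean $\pi'$ and variance at most $\pi'/n$. Thus the event $\mathcal G=\mathcal T\cap\{M\ge\pi'/2\}$ has probability at least $1-2\zeta$.

Let $h(\eta)=\mathbb E_\eta e^{-\tau_0/t}$. This is the equilibrium potential of $\{\eta_0=0\}$: it minimizes $\mathcal D(h)+\mu(h^2)/t$ among the functions equal to $1$ on that event (Fukushima, Oshima and Takeda, 2011). Comparison with the constant $1$ gives $\mathcal D(h)\le1/t$.

Move each droplet counted by $M$ back along $\gamma$ to $B_0$, where $h$ becomes equal to $1$. This gives
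$$\frac{\pi'}2\,\mu\big(\mathbf 1_{\mathcal G}(1-h)\big)\le\sum_{B,B'}\mu\big(\mathbf 1_{\mathcal T}\,\psi_\chi(B,B')\,\mathbf 1_{\mathcal A_{B,B'}}\,|h\circ\Theta_{B,B'}-h|\big).$$
By the Cauchy–Schwarz inequality and (8), the right side is at most $(2C_\zeta\pi')^{1/2}(e^{o(K)}/t)^{1/2}$.

For $t=e^{\varepsilon'K}/\pi$, it follows that $\mu(\mathbf 1_{\mathcal G}(1-h))\to0$. Since $\mathbb P_\eta(\tau_0>t)\le2(1-h(\eta))$ and $\zeta$ is arbitrary,
$$\mathbb P\big(\tau_0>e^{\varepsilon'K}/\pi\big)\to0. \tag{13}$$

*Proof of Theorem 3.1.* Fix $\varepsilon'>0$. Propositions 6.2 and 7.1 give $\pi\ge\rho\,e^{-2\varepsilon'K}$ for small $q$. By (10) and (12),
$$\rho\,e^{-3\varepsilon'K}\le D\le\rho\,e^{\varepsilon'K}.$$
By (11) and (13), with probability tending to $1$,
$$\rho^{-1}e^{-\varepsilon'K}\le\tau_0\le\rho^{-1}e^{3\varepsilon'K}.$$
Since $\log(1/\rho)\ge cK$ by Proposition 6.2, and $\varepsilon'$ is arbitrary, both limits follow.

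Finally, (10) and (12) give $\rho\ge\pi e^{-o(K)}$. Take $\varepsilon'=1$ in Proposition 7.1 and recall that $\Phi_*\le g(\sigma^2)\beta K$. This gives $\log(1/\rho)\le CK$. The bounds on $K$ are (4). ∎

Corollary 3.2 follows, because the median $\tau$ satisfies the same bounds as $\tau_0$.
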